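\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\GRS}{GRS}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\title{Field sizes of Reed--Solomon codes at the half-Singleton bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
A linear $[n,k]$ code corrects at most $n-2k+1$ insertions and
deletions, and Reed--Solomon codes attain this half-Singleton bound
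over exponentially large fields. We prove that fields of polynomial
size do not suffice at any fixed rate below one half. If
$n\ge(2+\varepsilon)k$, then every generalized Reed--Solomon code
over $\F_q$ misses the bound by at least
$\lfloor ck^{1/5}/\log q\rfloor$, where $c>0$ depends only on
$\varepsilon$. An optimal code therefore has $q>2^{ck^{1/5}}$; the
earlier lower bound is at most cubic in $n$. The argument contracts
a family of linear functionals by split polynomials, and compares
the supply of contractions with the number that survive a random
sample. It also gives field-size bounds for Vandermonde matrices
without vanishing minors and for Chebotar\"ev's theorem on roots of
unity.
\end{abstract}
\begin{quote}\small
\noindent\textbf{Keywords:} Reed--Solomon code; insertions and
deletions; half-Singleton bound; field size; split polynomial;
Vandermonde matrix.\par
\noindent\textbf{2020 Mathematics Subject Classification:}
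Primary 94B65; Secondary 94B50, 11T06, 05D40.
\end{quote}

\section{Introduction}
Let $\alpha=(\alpha_1,\ldots,\alpha_n)$ be a sequence of distinct
elements of the finite field $\F_q$, and let $v\in(\F_q^*)^n$. For
$1\le k\le n$, the \emph{generalized Reed--Solomon code} with these
data is
\[
 \GRS(\alpha,v,k)=\{(v_1f(\alpha_1),\ldots,v_nf(\alpha_n)):
 f\in\F_q[X],\ \deg f<k\}.
\]
It is a \emph{Reed--Solomon code} when every $v_i$ equals $1$. The
order of the evaluation points will matter throughout.

Two words $z,z'\in\F_q^n$ have a \emph{common subsequence} of length
$l$ if there are indices $i_1<\cdots<i_l$ and $j_1<\cdots<j_l$ with
$z_{i_e}=z'_{j_e}$ for $1\le e\le l$. For a code $C$, let $\ell(C)$
be the greatest length of a common subsequence of two distinct
codewords. Then $C$ corrects every pattern of $t$ insertions and
deletions exactly when $\ell(C)\le n-t-1$; see Levenshtein~\cite{Lev}.
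A linear $[n,k]$ code with $n\ge2k-1$ satisfies
\begin{equation}\label{eq:half}
 \ell(C)\ge2k-2,
\end{equation}
so it corrects at most $n-2k+1$ such errors. This is the
\emph{half-Singleton bound}, which originates with Cheng, Guruswami,
Haeupler and Li~\cite{CGHL}. We call $C$ \emph{optimal} if equality
holds in \eqref{eq:half}.

In the Hamming metric, Reed--Solomon codes are optimal as soon as
the field has $n$ elements. For insertions and deletions, optimality
requires a large number of determinants in the $\alpha_i$ to be
nonzero. The field-size problem asks how small $q$ can then be. Its
most basic form is whether $q$ can be polynomial in $n$.

Deletion correction by generalized Reed--Solomon codes was studied
by Wang, McAven and Safavi-Naini~\cite{WMS} and by Tonien and
Safavi-Naini~\cite{TS}. Duc, Liu, Tjuawinata and Xing~\cite{DLTX}
constructed optimal codes of dimension two. Con, Shpilka and
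Tamo~\cite{CST} proved that optimal Reed--Solomon codes exist in
every dimension, over fields of size
$\widetilde O\bigl(\binom n{2k-1}^2\bigr)$. They also proved that an
optimal Reed--Solomon code with $k\ge2$ satisfies
\begin{equation}\label{eq:cst}
 q\ge\frac12\left(\frac n{(2k-1)(k-1)}\right)^{(2k-1)/(k-1)},
\end{equation}
and they left open the gap between these estimates. For $k=2$ they
later showed that the correct order is $n^3$~\cite{CST2}. The bound
\eqref{eq:cst} weakens as $k$ grows, and at a fixed positive rate it
gives less than the trivial inequality $q\ge n$. We know of no
earlier superpolynomial lower bound in any range of parameters.

A second line of work shows that small fields come close.
Con, Guo, Li and Zhang~\cite{CGLZ} proved that a random Reed--Solomon
code over a field of size $n+2^{\operatorname{poly}(1/\eta)}k$
corrects $(1-\eta)n-2k+1$ errors with high probability. At the
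endpoint $n=2k$, Beelen, Con, Gruica, Montanucci and
Yaakobi~\cite{BCGMY} construct optimal codes over fields of size
$O(k^4)$. In list decoding, where random Reed--Solomon codes behave
similarly, exact optimality is known to require exponential
alphabets \cite{BDG,AGL}. The corresponding obstruction for
insertions and deletions has been missing.

The following theorem shows that polynomial fields do not suffice.
It applies to every field, every ordering of the evaluation points
and every choice of multipliers. Logarithms are to base two.

\begin{theorem}\label{thm:main}
For every $0<\varepsilon\le1$ there is a constant
$c=c(\varepsilon)>0$ with the following property. If $C$ is a
generalized Reed--Solomon code over $\F_q$ of dimension $k$ and
length $n\ge(2+\varepsilon)k$, then
\[
 \ell(C)\ge2k-2+\left\lfloor\frac{c\,k^{1/5}}{\log q}\right\rfloor.
\]
In particular, if $C$ is optimal, then $q>2^{ck^{1/5}}$.
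\end{theorem}

The resulting bound on $q$ is superpolynomial in $n$ whenever
$k/(\log n)^5$ tends to infinity. Some separation between $n$ and
$2k$ is necessary, by the construction in \cite{BCGMY}. The theorem
does not determine the true growth of the least field size, which
may well be exponential in $k$. It does not improve \eqref{eq:cst}
for bounded $k$, and it makes no assertion about arbitrary linear
codes. The constants are far too small for numerical use.

The plan of the proof is taken from Chen and Huang's classification
of the deep holes of full-length Reed--Solomon codes \cite{CH}; see
Fang~\cite{Fang} for another treatment of that problem. They attach
to a word a functional $\cL$ that is nonzero on split polynomials,
and pass to its \emph{contractions} $\cL(p_A\,\cdot)$, where $p_A$
has root set $A$. An unexpected deep hole has many distinct
contractions, all of which survive a test set, whereas a random test
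set has fewer survivors. We keep this comparison. A shifted
alignment of two codewords supplies a family of functionals, and
partial sums along the alignment show that its contractions are
widely spread.

The survivor count in \cite{CH} uses involutions of the projective
line and an evaluation set that fills the field. Our evaluation set
may be far smaller than any power of $q$, so this count has to be
replaced. We use a random hyperplane, as in the lower bound of Gopi,
Guruswami and Yekhanin for maximally recoverable codes \cite{GGY}.
It is hidden in a random sample by a planted second-moment argument,
in the manner of Mossel, Niles-Weed, Sun and Zadik~\cite{MNSZ}. The
necessary independence comes from the conditioning argument of
Montanari~\cite{Montanari} and Raghavendra and Tan~\cite{RT}. The
outcome is a container statement, related in spirit to the count of
planar arcs by Roche-Newton and Warren~\cite{RNW}.

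Three consequences follow; they are proved in
Appendix~\ref{app:corollaries}. The first describes the two extremes
at a fixed rate.

\begin{corollary}\label{cor:rate}
Fix $0<R<1/2$, let $k=\lfloor Rn\rfloor$, and let $n\to\infty$.
\begin{enumerate}
\item The least order $q(n)$ of a field carrying an optimal $[n,k]$
Reed--Solomon code satisfies
\[
 2^{\Omega(n^{1/5})}\le q(n)\le2^{O(n)}.
\]
\item If $q\le n^B$ for a fixed $B$, then an $[n,k]$ generalized
Reed--Solomon code over $\F_q$ corrects at most
$n-2k-\Omega(n^{1/5}/\log n)$ insertions and deletions.
\end{enumerate}
\end{corollary}

The contraction lemma behind the theorem also applies to coefficient
functionals. By Descartes' rule of signs, a real polynomial with $w$
nonzero terms has fewer than $w$ positive roots. No subset of a
small finite field can play the part of the positive reals.

\begin{corollary}\label{cor:sparse}
There is an absolute constant $c_0>0$ with the following property.
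Let $D\subseteq\F_q$ have size $n$, and let $s\ge0$ be an integer
with $(s+1)\log q\le c_0n^{1/5}$. Then, for some $w\ge1$, a
polynomial of degree less than $n$ with exactly $w$ nonzero terms
has at least $w+s$ roots in $D$. In particular, if every minor of the
Vandermonde matrix $(x^j)_{x\in D,\,0\le j<n}$ is nonzero, then
$q>2^{c_0n^{1/5}}$.
\end{corollary}

Chebotar\"ev's theorem states that every minor of the complex Fourier
matrix of prime order $p$ is nonzero. It is equivalent to the
uncertainty principle $|\supp f|+|\supp\widehat f|\ge p+1$ of
Tao~\cite{Tao}. Finite-field versions are considered in
\cite{EKL,Zhang}. The last corollary limits the fields in which they
can hold.

\begin{corollary}\label{cor:chebotarev}
Let $\zeta\in\F_q$ have prime order $p$, and let $s\ge0$ be an integer
with $(s+1)\log q\le c_0p^{1/5}$. There is a nonzero function
$f:\mathbb Z/p\mathbb Z\to\F_q$ whose transform
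$\widehat f(i)=\sum_jf(j)\zeta^{ij}$ satisfies
\[
 |\supp f|+|\supp\widehat f|\le p-s.
\]
Thus Chebotar\"ev's theorem fails for $\zeta$ unless
$q>2^{c_0p^{1/5}}$.
\end{corollary}

Section~\ref{sec:preliminaries} fixes the parameters and recalls two
probabilistic tools. Section~\ref{sec:contractions} constructs the
functionals and bounds the multiplicities of their contractions.
Section~\ref{sec:detectors} bounds the survivors.
Section~\ref{sec:completion} compares the two estimates and proves
Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:preliminaries}
Write $\cP_d$ for the space of polynomials over $\F_q$ of degree at
most $d$, and $p_A=\prod_{x\in A}(X-x)$ for $A\subseteq\F_q$. Put
$[d]=\{1,\ldots,d\}$. Throughout, $L$ is a positive multiple of
$256$, and
\begin{equation}\label{eq:parameters}
 V=\F_q^L,\qquad a=2^{23}L^4,\qquad m=512\,aL.
\end{equation}

Let $K\ge1$, and let $\cL$ be a linear functional on $\cP_{K+L-1}$.
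Its \emph{contraction} by a $K$-set $A\subseteq\F_q$ is the vector
\[
 \cL^A=\bigl(\cL(p_A),\cL(Xp_A),\ldots,\cL(X^{L-1}p_A)\bigr)\in V.
\]
A family $\cL_1,\ldots,\cL_a$ of such functionals is
\emph{nondegenerate} if the $aL$ functionals
\[
 P\longmapsto\cL_i(X^jP)\qquad(i\in[a],\ 0\le j<L)
\]
on $\cP_K$ span a space of dimension at least $15aL/16$.

For an integer $s\ge0$, a sequence of vectors in $V$ is
\emph{$s$-spanning} if every $L+s$ of its terms span $V$. When $s=0$,
this is the condition that defines an arc. A probability measure on
$V$ is \emph{$\theta$-thin} if every subspace of dimension at most
$L/2$ has measure at most $\theta$. We write $\nu^d$ for the $d$-fold
product of a measure $\nu$.

The first tool is a case of Hoeffding's inequality \cite{Hoeffding}.

\begin{lemma}\label{lem:hoeffding}
In $M$ independent trials with success probability at least $1/4$,
the probability of fewer than $M/8$ successes is at most $e^{-M/32}$.
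\end{lemma}

The second is the conditioning argument of \cite{Montanari,RT}. We
prove the form that we need. A random sequence is \emph{exchangeable}
if its law is invariant under permutations of its terms.

\begin{lemma}\label{lem:pinning}
Let $\xi_1,\ldots,\xi_a$ be an exchangeable sequence in a finite set
$\Omega$, and let $M,d$ be positive integers with $dM<a$. There is an
integer $t$ with $0\le t\le(d-1)M$ and the following property. Put
$\omega=(\xi_1,\ldots,\xi_t)$, and let $\nu_\omega$ be the conditional
law of $\xi_{t+1}$ given $\omega$. If $\mathcal G\subseteq\Omega^M$
contains $(\xi_{t+1},\ldots,\xi_{t+M})$ almost surely, then
\[
 \EE\log\frac1{\nu_\omega^M(\mathcal G)}\le\frac{M\log|\Omega|}d.
\]
\end{lemma}
\begin{proof}
The conditional entropies $H_j=H(\xi_{j+1}\mid\xi_1,\ldots,\xi_j)$
lie in $[0,\log|\Omega|]$. They are nonincreasing, by exchangeability.
Hence some $t\in\{0,M,\ldots,(d-1)M\}$ satisfies
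$H_t-H_{t+M}\le d^{-1}\log|\Omega|$.

Let $\mu_\omega$ be the conditional law of
$(\xi_{t+1},\ldots,\xi_{t+M})$ given $\omega$. It is supported on
$\mathcal G$, and each of its marginals is $\nu_\omega$. Jensen's
inequality shows that the relative entropy
$D(\mu_\omega\,\|\,\nu_\omega^M)$ is at least
$\log(1/\nu_\omega^M(\mathcal G))$. The chain rule gives
\[
 \EE\,D(\mu_\omega\,\|\,\nu_\omega^M)
 =\sum_{j=0}^{M-1}(H_t-H_{t+j})\le M(H_t-H_{t+M}).\qedhere
\]
\end{proof}

\section{Alignments and contraction multiplicities}
\label{sec:contractions}
We first express a long common subsequence by linear conditions on a
single polynomial. We then choose these conditions to form a
nondegenerate family, and show that the contractions of such a family
rarely lie in prescribed subspaces.

Let $C=\GRS(\alpha,v,k)$, and fix $N\ge0$ with $N+k\le n$. Divide the
positions into the \emph{head} $1,\ldots,N$, the \emph{chain}
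$N+1,\ldots,N+k$, and the remaining \emph{tail}. Along the chain, two
codewords will be matched with a shift of one place; alignments are
analysed through such chains in \cite{CGLZ}. Put $x_j=\alpha_{N+j}$
and $u_j=v_{N+j}$ for $j\in[k]$. For $h\in\cP_{k-1}$, define
$Sh\in\cP_{k-1}$ by interpolation from
\begin{equation}\label{eq:S}
 u_j\,(Sh)(x_j)=-\sum_{l=j}^{k-1}u_l\,h(x_l)\qquad(j\in[k]).
\end{equation}
For tail positions $i<i'$, define a linear functional on $\cP_{k-1}$ by
\begin{equation}\label{eq:functional}
 \cL_{i,i'}(h)=v_{i'}\,(Sh)(\alpha_{i'})-v_i\,(Sh+h)(\alpha_i).
\end{equation}

\begin{lemma}\label{lem:alignment}
Let $h\in\cP_{k-1}$ be nonzero, and suppose that $h(\alpha_i)=0$ for
$K$ head positions $i$. Let $d\ge0$, and let
$i_1<i_1'<\cdots<i_d<i_d'$ be tail positions with
$\cL_{i_e,i_e'}(h)=0$ for every $e\in[d]$. Then
$\ell(C)\ge K+k-1+d$.
\end{lemma}
\begin{proof}
Let $z$ and $z'$ be the codewords of $Sh+h$ and $Sh$, respectively.
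They are distinct because $h\ne0$. They agree at the $K$ given head
positions. Subtracting consecutive instances of \eqref{eq:S} gives
\[
 u_j\,(Sh+h)(x_j)=u_{j+1}\,(Sh)(x_{j+1}),
\]
so $z_{N+j}=z'_{N+j+1}$ for $j\in[k-1]$. Finally,
\eqref{eq:functional} gives $z_{i_e}=z'_{i_e'}$ for $e\in[d]$. In the
order listed, the indices increase in both words.
\end{proof}

Lagrange interpolation expresses $S$ through partial sums of simple
fractions. Put $p=\prod_{j\in[k]}(X-x_j)$ and
$w_j=1/(u_jp'(x_j))\ne0$. For $y\notin\{x_1,\ldots,x_k\}$, exchanging
the order of summation gives
\begin{equation}\label{eq:lagrange}
 (Sh)(y)=-p(y)\sum_{l=1}^{k-1}u_l\,h(x_l)\,\sigma_l(y),
 \qquad \sigma_l(y)=\sum_{j=1}^l\frac{w_j}{y-x_j}.
\end{equation}
Assume now that $m\le k-1$. For such $y$, define the linear map
\[
 T_y:\cP_{L-1}\longrightarrow\F_q^m,\qquad
 r\longmapsto\bigl(r(x_l)\,\sigma_l(y)\bigr)_{l\in[m]}.
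\]
The residues of the partial sums are triangular. This forces most
of the maps $T_y$ to have nearly full rank modulo any small subspace.

\begin{lemma}\label{lem:increment}
Let $U\subseteq\F_q^m$ be a subspace of dimension at most $2aL$.
For all but fewer than $256m$ elements
$y\in\F_q\setminus\{x_1,\ldots,x_k\}$,
\[
 \dim\bigl(U+T_y(\cP_{L-1})\bigr)\ge\dim U+L-L/128.
\]
\end{lemma}
\begin{proof}
Put $e=L/256$. For $i\in\{1,L+1,\ldots,m-L+1\}$, let $F_i$ be the
image of the map
\[
 \cP_{L-1}\longrightarrow\F_q^m,\qquad
 r\longmapsto\bigl(r(x_l)\,\one_{l\ge i}\bigr)_{l\in[m]}.
\]
The coordinates $i,\ldots,i+L-1$ determine $r$, and all earlier
coordinates vanish. Hence each $F_i$ has dimension $L$, and the sum
of these $512a$ spaces is direct. Consequently
$\sum_i\dim(F_i\cap U)\le2aL$, and we can fix $i$ with
$\dim(F_i\cap U)\le e$.

Let $Y$ be an indeterminate, and put $p_0(Y)=\prod_{j\in[m]}(Y-x_j)$.
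For $l\in[m]$, the product $p_0(Y)\sigma_l(Y)$ is a polynomial of
degree less than $m$, and its value at $x_i$ is
$w_ip_0'(x_i)\one_{l\ge i}$. Choose bases of $\cP_{L-1}$ and
$\F_q^m/U$, and let $B(Y)$ be the polynomial matrix of
$p_0(Y)T_Y$ followed by the quotient map. By the choice of $i$,
the rank of $B(x_i)$ is at least $L-e$. Some square submatrix of
$B(Y)$ of order $L-e$ therefore has a nonzero determinant
$\Delta(Y)$, and $\deg\Delta<Lm$.

If $B(y)$ has rank at most $L-2e$, then this submatrix has corank at
least $e$ at $y$. Constant row operations make $e$ of its rows
divisible by $Y-y$, so $(Y-y)^e$ divides $\Delta$. There are fewer
than $Lm/e=256m$ such elements $y$. For every other $y$ in the stated
range, $p_0(y)\ne0$, and $T_y$ has rank greater than $L-2e$ modulo $U$.
\end{proof}

We can now select the tail positions one at a time.

\begin{lemma}\label{lem:nondegenerate}
Suppose that $m\le k-1$ and that the tail has at least $256m+2a$
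positions. Put $K=k-L$. There are tail positions
$i_1<i_1'<\cdots<i_a<i_a'$ for which the family
$\cL_e=\cL_{i_e,i_e'}$, $e\in[a]$, is nondegenerate.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:increment} $2a$ times, each time with $U$ equal
to the sum of the images already chosen. This gives $2a$ distinct
tail positions such that the images of the corresponding maps $T_y$
span a space of dimension at least $2a(L-L/128)$. Name the positions
$i_1<i_1'<\cdots<i_a<i_a'$, and put $y_e=\alpha_{i_e}$ and
$y_e'=\alpha_{i_e'}$. The map
\[
 (r_e,r_e')_{e\in[a]}\longmapsto
 \sum_{e}\bigl(T_{y_e}r_e+T_{y_e'}r_e'\bigr)
\]
on $\cP_{L-1}^{2a}$ has a kernel of dimension at most $aL/64$.
The scalars $\lambda_e=v_{i_e}p(y_e)$ and $\lambda_e'=v_{i_e'}p(y_e')$
are nonzero. Restricting the map to the $aL$-dimensional space of
tuples $(\lambda_er_e,-\lambda_e'r_e)_e$ shows that the vectors
\[
 b_{e,j}=\lambda_eT_{y_e}(X^j)-\lambda_e'T_{y_e'}(X^j)\in\F_q^m
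 \qquad(e\in[a],\ 0\le j<L)
\]
span a space of dimension at least $aL-aL/64$.

Let $\mathcal Z$ be the space of polynomials in $\cP_K$ that vanish at
$x_{m+1},\ldots,x_{k-1}$ and at $y_1,\ldots,y_a$. For
$P\in\mathcal Z$, equations \eqref{eq:functional} and
\eqref{eq:lagrange} give
\begin{equation}\label{eq:pairing}
 \cL_e(X^jP)=\sum_{l=1}^mu_lP(x_l)\,(b_{e,j})_l.
\end{equation}
We have $\dim\mathcal Z\ge K+1-(k-1-m)-a\ge m-L-a$. The map
$P\mapsto(u_lP(x_l))_{l\in[m]}$ is injective on $\mathcal Z$, since a
polynomial in its kernel has $k-1+a>K$ roots. The annihilator of its
image thus has dimension at most $L+a$. It follows that the functionals
\eqref{eq:pairing} on $\mathcal Z$ span a space of dimension at least
\[
 aL-aL/64-(L+a)\ge15aL/16,
\]
where we used $L+a\le2a\le aL/128$. Their extensions to $\cP_K$ span
a space at least as large.
\end{proof}

To use nondegeneracy, we need to know that a subspace contains few
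split polynomials. This is a routine deletion--contraction count.

\begin{lemma}\label{lem:split}
Let $D\subseteq\F_q$ have size $N\ge K\ge1$, and let
$U\subseteq\cP_K$ be a subspace of codimension $\gamma$. If $A$ is a
uniformly random $K$-subset of $D$, then
$\PP(p_A\in U)\le(K/N)^\gamma$.
\end{lemma}
\begin{proof}
We may assume that $d=\dim U\ge1$. We show by induction on $N$, for
all $0\le K\le N$, that at most $\binom{N-K+d-1}{d-1}$ sets $A$ have
$p_A\in U$. If $d=1$ or $K\in\{0,N\}$, there is at most one such set.
Otherwise choose $x\in D$, and put
\[
 U_x=\{P/(X-x):P\in U,\ P(x)=0\}\subseteq\cP_{K-1}.
\]
If all of $U$ vanishes at $x$, then every relevant $A$ contains $x$,
and induction applies to $U_x$, which has dimension $d$. If not,
then $\dim U_x=d-1$. By induction, at most $\binom{N-K+d-2}{d-2}$ of
the sets contain $x$, and at most $\binom{N-K+d-2}{d-1}$ avoid it.
These numbers add up to the asserted bound. Since $d=K+1-\gamma$,
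the probability is at most
\[
 \binom{N-\gamma}{K-\gamma}\Big/\binom NK
 =\prod_{i=0}^{\gamma-1}\frac{K-i}{N-i}\le(K/N)^\gamma.\qedhere
\]
\end{proof}

The multiplicity bound needed in Section~\ref{sec:completion} is
now immediate.

\begin{lemma}\label{lem:multiplicity}
Let $\cL_1,\ldots,\cL_a$ be a nondegenerate family on $\cP_{K+L-1}$,
and let $A$ be a uniformly random $K$-subset of a set
$D\subseteq\F_q$ with $|D|\ge K$. Fix $I\subseteq[a]$ with $|I|=a/4$,
and subspaces $W_i\subseteq V$ of dimension at most $L/2$ for
$i\in I$. Then
\[
 \PP\bigl(\cL_i^A\in W_i\text{ for every }i\in I\bigr)
 \le(K/|D|)^{aL/16}.
\]
\end{lemma}
\begin{proof}
The linear map $\Theta:\cP_K\to V^a$ given by
$\Theta(P)=(\cL_i(X^jP))_{i,j}$ has rank at least $15aL/16$. The event
says that $\Theta(p_A)$ lies in a fixed subspace of dimension at most
$7aL/8$. The inverse image of this subspace has codimension at least
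$15aL/16-7aL/8=aL/16$. Apply Lemma~\ref{lem:split}.
\end{proof}

\section{Hyperplane detectors}\label{sec:detectors}
We now show that a random $s$-spanning sequence must have many terms
in a short list of subspaces. The main step is that independent
samples from a thin measure are rarely $s$-spanning. Throughout this
section, $s\ge0$ is an integer, $Q$ is a real number, and
\begin{equation}\label{eq:Q}
 q^{s+1}\le Q,\qquad 400L^2\le Q\le2^{L/4},\qquad
 \theta=Q^{-8},\qquad b=L+s.
\end{equation}
In particular, $b\le2L$.

A random hyperplane samples a thin measure accurately, even if it is
required to contain a given small subspace.

\begin{lemma}\label{lem:variance}
Let $\nu$ be $\theta$-thin, and let $\Lambda\subseteq V$ be a subspace
of dimension less than $L/2$. Choose $\varphi$ uniformly among the
linear forms on $V$ that vanish on $\Lambda$. For every
$f:V\to[-1,1]$,
\[
 \EE\left(q\int_{\ker\varphi}f\,d\nu-\int f\,d\nu\right)^2
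 \le3q^2\theta.
\]
\end{lemma}
\begin{proof}
Write $Z=q\int_{\ker\varphi}f\,d\nu$ and $\bar f=\int f\,d\nu$.
A vector outside $\Lambda$ lies in $\ker\varphi$ with probability
$1/q$, so $|\EE Z-\bar f|\le q\theta$. Two vectors that are linearly
independent modulo $\Lambda$ both lie in $\ker\varphi$ with
probability $1/q^2$. Any other pair $(x,x')$ has $x\in\Lambda$ or
$x'\in\Lambda+\F_qx$, and these pairs have $\nu^2$-measure at most
$2\theta$. Hence $\EE Z^2\le\bar f^{\,2}+2q^2\theta$. It follows that
$\EE(Z-\bar f)^2\le2q^2\theta+2q\theta\le3q^2\theta$.
\end{proof}

We next plant a tuple that fails to span $V$. The planting stops as
soon as failure is certain, which keeps the density bounded. For a
function $G$ on $V^b$ and a set $O\subseteq[b]$, let $G_O$ be the
function obtained by integrating out, with respect to $\nu$, the
coordinates outside $O$. Its arguments are listed in increasing order.

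\begin{lemma}\label{lem:planted}
Let $\nu$ be $\theta$-thin. There is a function $G:V^b\to[0,3Q]$ with
$\int G\,d\nu^b=1$ and the following properties.
\begin{enumerate}
\item If the terms of $y\in V^b$ span $V$, then $G(y)\le1/2$.
\item If $|O|\le L/2$, then $\int|G_O-1|\,d\nu^{|O|}\le Q^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a linear form $\varphi$ on $V$ \emph{good} if
$|q\,\nu(\ker\varphi)-1|\le1/(2b)$. The zero form is not good. By
Lemma~\ref{lem:variance} with $\Lambda=0$ and $f=1$, and Chebyshev's
inequality, the proportion $\delta$ of forms that are not good
satisfies $\delta\le12b^2q^2\theta\le1/2$. For a good form $\varphi$,
let $\nu_\varphi$ be $\nu$ conditioned on $\ker\varphi$. Since
$(1-1/(2b))^b\ge1/2$, we have
\begin{equation}\label{eq:good}
 \nu(\ker\varphi)^{-j}\le2q^j\qquad(0\le j\le b).
\end{equation}

If the terms of $y\in V^b$ do not span $V$, let $\tau(y)$ be the least
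$j$ for which $y_1,\ldots,y_j$ have rank $j-s-1$. Such a $j$ exists,
because length minus rank grows by at most one at each step and is
at least $b-(L-1)=s+1$ at the end.

Define a random tuple $\mathbf y\in V^b$ as follows. Choose $\varphi$
uniformly. If it is not good, draw $\mathbf y$ from $\nu^b$. If it is
good, draw $\mathbf z$ from $\nu_\varphi^b$, put
$\mathbf y_j=\mathbf z_j$ for $j\le\tau(\mathbf z)$, and draw the
remaining terms independently from $\nu$. In the second case,
$\mathbf y$ has rank at most $b-s-1<L$, and
$\tau(\mathbf y)=\tau(\mathbf z)$. The law of $\mathbf y$ therefore
has a density $G$ with respect to $\nu^b$, where $G(y)=\delta$ if $y$
spans $V$, and otherwise
\[
 G(y)=\delta+q^{-L}\sum_{\varphi\text{ good}}\
 \prod_{j=1}^{\tau(y)}\frac{\one_{\varphi(y_j)=0}}{\nu(\ker\varphi)}.
\]
This proves the first property. Exactly $q^{L-\tau(y)+s+1}$ forms
vanish on $y_1,\ldots,y_{\tau(y)}$. Thus \eqref{eq:good} gives
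$G\le1+2q^{s+1}\le3Q$.

For the second property, write $O=\{j_1<\cdots<j_d\}$, and let $G_i$
be the density of $(\mathbf y_{j_1},\ldots,\mathbf y_{j_i})$. Thus
$G_0=1$ and $G_d=G_O$. Fix $i<d$ and a linearly independent tuple
$y\in(\supp\nu)^i$, with span $\Lambda$. We claim that
\begin{equation}\label{eq:step}
 \int|G_{i+1}(y,x)-G_i(y)|\,d\nu(x)\le16Q^{-3}.
\end{equation}
Let $f(x)$ be the sign of $G_{i+1}(y,x)-G_i(y)$, and put
$f_0=f-\int f\,d\nu$. Let $\mathcal Y$ be the event that
$(\mathbf y_{j_1},\ldots,\mathbf y_{j_i})=y$. The left side of
\eqref{eq:step} equals
\begin{equation}\label{eq:test}
 \nu^i(y)^{-1}\,\EE\bigl[\one_{\mathcal Y}\,
 f_0(\mathbf y_{j_{i+1}})\bigr].
\end{equation}
Let $\mathcal A$ be the event that $\varphi$ is good and
$\tau(\mathbf z)\ge j_{i+1}$. It is determined by $\varphi$ and the
terms of $\mathbf y$ before position $j_{i+1}$. Given these data, the
law of $\mathbf y_{j_{i+1}}$ is $\nu_\varphi$ on $\mathcal A$ and
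$\nu$ off $\mathcal A$. Only $\mathcal A$ contributes to
\eqref{eq:test}, since $\int f_0\,d\nu=0$.

On $\mathcal A\cap\mathcal Y$ we have
$(\mathbf z_{j_1},\ldots,\mathbf z_{j_i})=y$. For every good form
$\psi$, inequality \eqref{eq:good} therefore gives
\[
 \PP(\varphi=\psi,\ \mathcal A,\ \mathcal Y)
 \le q^{-L}\nu_\psi^i(y)
 \le2q^{i-L}\,\nu^i(y)\,\one_{\psi(\Lambda)=0}.
\]
Moreover, $q\,\nu(\ker\psi)\ge1/2$ implies
$|\int f_0\,d\nu_\psi|\le2|q\int_{\ker\psi}f_0\,d\nu|$. Exactly
$q^{L-i}$ forms vanish on $\Lambda$, so \eqref{eq:test} is at most
\[
 4\,\EE_{\psi(\Lambda)=0}
 \left|q\int_{\ker\psi}f_0\,d\nu\right|
 \le4\sqrt{12q^2\theta}\le16Q^{-3}.
\]
Here we applied Lemma~\ref{lem:variance} to $f_0/2$. This proves
\eqref{eq:step}.

Let $\Delta_i$ be the integral of $|G_i-1|$ over the linearly
independent $i$-tuples. Then $\Delta_0=0$, and \eqref{eq:step} gives
$\Delta_{i+1}\le\Delta_i+16Q^{-3}$. Thinness shows that the dependent
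$d$-tuples have $\nu^d$-measure at most $d\theta$. Since $G_d$ is
nonnegative and has integral one,
\[
 \int|G_d-1|\,d\nu^d=2\int\max\{1-G_d,0\}\,d\nu^d
 \le2\Delta_d+2d\theta\le17LQ^{-3}\le Q^{-2}.\qedhere
\]
\end{proof}

The planted tuple can be hidden in a sample that is larger by only a
constant factor.

\begin{lemma}\label{lem:detector}
If $\nu$ is $\theta$-thin, then a sequence of $128L$ independent
samples from $\nu$ is $s$-spanning with probability at most $16/Q$.
\end{lemma}
\begin{proof}
Let $\mathbf x$ be the sequence, and take $G$ from
Lemma~\ref{lem:planted}. For a $b$-set $B\subseteq[128L]$, let
$\mathbf x_B$ be the corresponding subsequence. Let $Z$ be the average
of $G(\mathbf x_B)$ over all $B$. Then $\EE Z=1$, and $Z\le1/2$
whenever $\mathbf x$ is $s$-spanning.

Fix two sets $B,B'$. Conditioning on $\mathbf x_{B\cap B'}$ shows
that the covariance of $G(\mathbf x_B)$ and $G(\mathbf x_{B'})$ is
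\[
 \int(G_O-1)(G_{O'}-1)\,d\nu^{|B\cap B'|},
\]
where $O$ and $O'$ record the places of $B\cap B'$ within $B$ and
$B'$. If $|B\cap B'|\le L/2$, this is at most $3Q\cdot Q^{-2}$. In
every case the covariance is at most $3Q$, because $0\le G\le3Q$ and
$G$ has integral one. The proportion of pairs with $|B\cap B'|>L/2$
is at most
\[
 \binom b{L/2+1}\left(\frac b{128L}\right)^{L/2+1}
 \le2^{2L}\,64^{-L/2}=2^{-L}\le Q^{-4}.
\]
Thus $\Var Z\le3/Q+3/Q^3\le4/Q$. Chebyshev's inequality gives
$\PP(Z\le1/2)\le16/Q$.
\end{proof}

We finally remove the independence assumption. A short initial
segment of an exchangeable sequence determines a list of subspaces
that captures many of its terms.

\begin{lemma}\label{lem:survivors}
Let $\xi_1,\ldots,\xi_a$ be an exchangeable random sequence in $V$ that
is almost surely $s$-spanning. There are an integer $0\le t\le a/L$
and, for each $\omega\in V^t$, a list $\mathcal W_\omega$ of at most
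$4Q^8$ subspaces of dimension at most $L/2$, with the following
property. With probability at least $1/3$, at least $a/4$ terms of
the sequence lie in members of $\mathcal W_{(\xi_1,\ldots,\xi_t)}$.
\end{lemma}
\begin{proof}
Put $M=2^{10}L$ and $d=8ML$, so that $dM=2^{23}L^3=a/L$. Apply
Lemma~\ref{lem:pinning}, with $\mathcal G$ the set of $s$-spanning
$M$-tuples. It gives $t\le a/L$ such that, for
$\omega=(\xi_1,\ldots,\xi_t)$,
\begin{equation}\label{eq:pinned}
 \EE\log\frac1{\nu_\omega^M(\mathcal G)}
 \le\frac{ML\log q}d\le\frac{\log Q}8.
\end{equation}

For values of $\omega$ of probability zero, take the empty list. For
the others, construct $\mathcal W_\omega$ greedily. As long as some
subspace of dimension at most $L/2$ has $\nu_\omega$-measure greater
than $\theta/4$ outside the subspaces already chosen, add it to the
list. This takes at most $4/\theta=4Q^8$ steps. Let $E_\omega$ be the
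set of vectors that lie in no member of the list.

Suppose that $\nu_\omega(E_\omega)\ge1/4$. Then $\nu_\omega$
conditioned on $E_\omega$ is $\theta$-thin. By
Lemma~\ref{lem:hoeffding}, at least $128L$ of $M$ independent samples
from $\nu_\omega$ fall in $E_\omega$, except with probability
$e^{-32L}$. Given their positions, the first $128L$ of these are
independent samples from the conditioned measure.
Lemma~\ref{lem:detector} now gives
\[
 \nu_\omega^M(\mathcal G)\le16/Q+e^{-32L}\le17/Q\le Q^{-1/2}.
\]
By \eqref{eq:pinned}, the case $\nu_\omega(E_\omega)\ge1/4$ therefore
has probability at most $1/4$. Hence
\[
 \EE\,\nu_\omega(E_\omega)\le\frac14+\frac34\cdot\frac14=\frac7{16}.
\]
Given $\omega$, each $\xi_i$ with $i>t$ has law $\nu_\omega$. The
expected number of terms in $E_\omega$ is thus at most
$t+7a/16\le a/2$. By Markov's inequality, this number is less than
$3a/4$ with probability at least $1/3$.
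\end{proof}

\section{Vanishing contractions and completion of the proof}
\label{sec:completion}
The multiplicity bound and the survivor bound are incompatible when
the field is small. We record the conclusion for an arbitrary
nondegenerate family, since the appendix also uses it.

\begin{lemma}\label{lem:vanishing}
For every $0<\beta\le1$ there is a number $L_0(\beta)$ with the
following property. Suppose that $L\ge L_0(\beta)$, and that the
integer $s\ge0$ satisfies
\begin{equation}\label{eq:small-field}
 (s+1)\log q\le\beta L/128.
\end{equation}
Let $\cL_1,\ldots,\cL_a$ be a nondegenerate family on $\cP_{K+L-1}$,
and let $D\subseteq\F_q$ satisfy $|D|\ge2^\beta K$. Then there are a
$K$-set $A\subseteq D$ and a nonzero polynomial $r\in\cP_{L-1}$ such
that $\cL_i(rp_A)=0$ for at least $L+s$ indices $i$.
\end{lemma}
\begin{proof}
Put $Q=2^{\beta L/128}$, and choose $L_0(\beta)$ so that $Q\ge400L^2$
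whenever $L\ge L_0(\beta)$. Then \eqref{eq:Q} holds. If $L+s$ of the
vectors $\cL_i^A$ fail to span $V$, they are annihilated by a nonzero
linear form, whose coefficients define the required polynomial $r$.
We may therefore suppose, for a contradiction, that
$(\cL_1^A,\ldots,\cL_a^A)$ is $s$-spanning for every $K$-set
$A\subseteq D$.

Choose $A$ and a permutation $\pi$ of $[a]$ uniformly and
independently, and put $\xi_i=\cL_{\pi(i)}^A$. This sequence is
exchangeable and $s$-spanning. Take $t$ and the lists
$\mathcal W_\omega$ from Lemma~\ref{lem:survivors}. With probability at
least $1/3$, there are $\omega\in V^t$, a set $I\subseteq[a]$ of size
$a/4$, and subspaces $W_i\in\mathcal W_\omega$ such that $\xi_i\in W_i$
for every $i\in I$.

Since $Lt\le a$, the number of choices for $\omega$, $I$ and
$(W_i)_{i\in I}$ is at most
\[
 q^{Lt}\,2^a\,(4Q^8)^{a/4}\le Q^{4a}.
\]
For each choice, condition on $\pi$ and apply
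Lemma~\ref{lem:multiplicity}. The probability that $\xi_i\in W_i$ for
every $i\in I$ is at most $2^{-\beta aL/16}=Q^{-8a}$. The union bound
gives $1/3\le Q^{-4a}$, which is false.
\end{proof}

It remains to fit the head, the chain and the tail into the length of
the code.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define $\beta$ by $2^\beta=1+\varepsilon/2$. Let $L$ be the largest
multiple of $256$ with $2^{42}L^5\le\varepsilon k$. There is
$k_0=k_0(\varepsilon)$ such that, for all $k\ge k_0$,
\[
 L\ge L_0(\beta)\qquad\text{and}\qquad
 L\ge2^{-10}(\varepsilon k)^{1/5}.
\]
Choose $c>0$ with $c\le2^{-17}\beta\varepsilon^{1/5}$ and
$ck_0^{1/5}<1$, and put $s=\lfloor ck^{1/5}/\log q\rfloor-1$. We must
show that $\ell(C)\ge2k-1+s$.

If $s=-1$, apply Lemma~\ref{lem:alignment} with $N=K=k-1$, $d=0$, and
$h=\prod_{i<k}(X-\alpha_i)$. It gives $\ell(C)\ge2k-2$.

Suppose that $s\ge0$. Then $k\ge k_0$, and
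\[
 (s+1)\log q\le ck^{1/5}\le\beta L/128,
\]
so \eqref{eq:small-field} holds. Put $K=k-L$ and
$N=\lceil2^\beta K\rceil$. We have $N\le(1+\varepsilon/2)k$, so the
number of tail positions is
\[
 n-N-k\ge\varepsilon k/2\ge2^{41}L^5\ge256m+2a.
\]
Also $m=2^{32}L^5\le k-1$. Lemma~\ref{lem:nondegenerate} therefore
provides tail positions $i_1<i_1'<\cdots<i_a<i_a'$ whose functionals
form a nondegenerate family on $\cP_{k-1}=\cP_{K+L-1}$.

Apply Lemma~\ref{lem:vanishing} with $D=\{\alpha_1,\ldots,\alpha_N\}$.
It gives a nonzero polynomial $h=rp_A\in\cP_{k-1}$ that vanishes at
$K$ head positions and is annihilated by $L+s$ of these functionals.
By Lemma~\ref{lem:alignment},
\[
 \ell(C)\ge(k-L)+(k-1)+(L+s)=2k-1+s.
\]
This proves the inequality. If $C$ is optimal, the integer part in
the statement must vanish, so $\log q>ck^{1/5}$.
\end{proof}

\appendix
\section{Proofs of the corollaries}\label{app:corollaries}
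The first corollary follows from Theorem~\ref{thm:main}, and the other
two from Lemma~\ref{lem:vanishing}.

\begin{proof}[Proof of Corollary~\ref{cor:rate}]
Take $\varepsilon=\min\{1,1/R-2\}$, so that $n\ge(2+\varepsilon)k$.
The lower bound in the first assertion is the last statement of
Theorem~\ref{thm:main}. The upper bound is the existence theorem of
Con, Shpilka and Tamo~\cite{CST} recalled in the introduction, because
$\binom n{2k-1}\le2^n$. For the second assertion, the number of
correctable errors is
\[
 n-1-\ell(C)\le n-2k+1-
 \left\lfloor\frac{ck^{1/5}}{B\log n}\right\rfloor.\qedhere
\]
\end{proof}

For sparse polynomials we use coefficients spaced $L$ places apart.

\begin{proof}[Proof of Corollary~\ref{cor:sparse}]
Let $L$ be the largest multiple of $256$ with $2^{24}L^5\le n$. If
$c_0$ is small enough, the hypothesis $(s+1)\log q\le c_0n^{1/5}$
forces $L\ge L_0(1)$ and implies \eqref{eq:small-field} with
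$\beta=1$. Put $K=aL$, so that $2K\le n$. For $i\in[a]$, let $\cL_i$
extract the coefficient of $X^{iL}$ from a polynomial in
$\cP_{K+L-1}$. The functionals $P\mapsto\cL_i(X^jP)$ extract the
coefficients of $X,X^2,\ldots,X^K$ from $P$. They are linearly
independent on $\cP_K$, so the family is nondegenerate.

Lemma~\ref{lem:vanishing} gives a nonzero polynomial $rp_A$ of degree
at most $K+L-1<n$, with $K$ roots in $D$. At least $L+s$ of its $K+L$
coefficients vanish, so it has $w\le K-s$ nonzero terms. For the last
assertion take $s=0$. The $w$ exponents that occur, together with any
$w$ of the roots, index a singular square submatrix.
\end{proof}

The uncertainty statement is the case of a group of roots of unity.

\begin{proof}[Proof of Corollary~\ref{cor:chebotarev}]
Apply Corollary~\ref{cor:sparse} to
$D=\{1,\zeta,\ldots,\zeta^{p-1}\}$, and let $f(j)$ be the coefficient
of $X^j$ in the resulting polynomial. Then $|\supp f|=w$. Since
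$\widehat f(i)$ is the value of the polynomial at $\zeta^i$, we have
$|\supp\widehat f|\le p-w-s$. The assertion about minors is the last
statement of Corollary~\ref{cor:sparse}.
\end{proof}

\end{document}
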